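\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\ad}[1]{\langle #1\rangle}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\Sp}{\mathrm{Sp}}

\title[Failure of sharpness for monotone IPS]{Failure of sharpness for monotone Interacting Particle Systems with positive rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
B\'erard, Dembin and Mar\^ech\'e proved that an ergodic monotone Interacting Particle System (IPS) with an absorbing state can be made exponentially ergodic by an arbitrarily small perturbation. They asked whether the absorbing state is needed. We show that it is. In every sufficiently large dimension, we construct a non-empty open set of monotone, translation-invariant, finite-range IPS on $\{0,1\}^{\Z^d}$ that are all ergodic and all converge at a polynomial speed.
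\end{abstract}

\maketitle
\textbf{MSC classification:} Primary 60K35; Secondary 82C22, 68Q80.

\textbf{Keywords:} interacting particle systems, sharpness, polynomial ergodicity, self-simulation.

\section{Introduction}

\subsection{Sharpness beyond absorbing IPS}

A phase transition is \emph{sharp} when exponential decay holds all the way up to the critical point. The classical examples are Bernoulli percolation \cite{AB,Men} and the contact process \cite{BG}. B\'erard, Dembin and Mar\^ech\'e \cite{BDM} gave a formulation for monotone IPS that does not refer to a parameter: every ergodic system should be a limit of exponentially ergodic ones. They proved this when the all-$0$ configuration is absorbing, and asked in \cite[Section 1.5]{BDM} whether it holds for all monotone IPS.

By symmetry, their theorem also applies when the all-$1$ configuration is absorbing. A monotone IPS for which neither configuration is absorbing has strictly positive rates, so this is the only remaining case. We show that sharpness fails there. In high dimension, ergodic systems that converge slowly can form a whole phase, which no small perturbation leaves.

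\subsection{Model and results}

Let $c=(c_0,c_1)$ be a pair of functions from $\{0,1\}^{\Z^d}$ to $\R_+$ that depend only on the spins in $\{-R,\dots,R\}^d$. The IPS with rates $c$ has generator
\[
\mathcal Lf(\xi)=\sum_{p\in\Z^d}\sum_{i\in\{0,1\}}c_i(\xi(p+\cdot))\,\big(f(\xi^{p,i})-f(\xi)\big),
\]
where $\xi^{p,i}$ is $\xi$ with the spin at $p$ set to $i$. The rates are \emph{monotone} if $c_1$ is non-decreasing and $c_0$ is non-increasing. Let $\mathscr M_R$ be the set of monotone rates of range $R$, and let $\|\cdot\|$ be the supremum norm. For monotone rates, the function
\[
\delta_c(t)=\P(X_t(0)=1\mid X_0=\mathbf 1)-\P(X_t(0)=1\mid X_0=\mathbf 0)
\]
is non-negative and non-increasing, and the IPS is ergodic if and only if $\delta_c(t)\to0$; see \cite[Chapter III]{Lig}. The IPS is \emph{exponentially ergodic} if $\delta_c$ decays exponentially. Theorem 1.1 of \cite{BDM} states that if $c\in\mathscr M_R$ is ergodic and $c_1(\mathbf 0)=0$, then $(c_0+\varepsilon,c_1)$ is exponentially ergodic for every $\varepsilon>0$.

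\begin{thm}\label{t:main}
Let $d\ge10^9$ and $0<\lambda\le10^{-3}$. There exist $R$, rates $c\in\mathscr M_R$ with values in $[\frac12-\lambda,\frac12+\lambda]$, and $\varepsilon>0$, such that the following holds.
\begin{itemize}
\item[(i)] If $c'\in\mathscr M_R$ and $\|c'-c\|\le\varepsilon$, then $\delta_{c'}(t)\le t^{-d/10^6}$ for all large $t$.
\item[(ii)] If $c'$ is monotone, of any finite range, and $\|c'-c\|\le\varepsilon$, then $\delta_{c'}(t)\ge t^{-10^6d}$ for all large $t$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:main}
For $d\ge10^9$ and a suitable $R$, the space $\mathscr M_R$ contains a non-empty open set of ergodic rates, none of which is exponentially ergodic.
\end{cor}

The question of \cite{BDM} therefore has a negative answer. Corollary 1.2 of \cite{BDM}, which gives exponential ergodicity in the interior of the ergodic set, does not extend beyond absorbing systems either. We have not tried to optimize the constants.

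\subsection{Sketch of proof}

We need information that survives noise for a long time, but on a set whose density tends to zero. We build a tower of monotone cellular systems, called \emph{networks}. The network of level $k$ works at scale $L_k$ and simulates the network of level $k+1$. The IPS simulates the lowest network.

All activity at level $k$ comes from rare random \emph{seeds}, of density about $L_k^{-0.9d}$. A seed creates an object with a bounded lifetime. The object has a memory and two transversal antennas, each of side about $L_k$ and dimension about $d/2$. Since $0.9>1/2$, the objects occupy a vanishing fraction of space, and parallel antennas rarely touch. Since $0.9<1$, the receiving antenna of an object crosses the emitting antennas of many older objects. The objects can thus hand the state of level $k+1$ from one generation to the next. Errors are removed by a majority vote between distant copies.

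The lower bound on $\delta$ follows because a level-$k$ seed has a visible effect after a time $L_k$. For the upper bound, note that an object with an empty memory emits nothing. Away from the activity of level $k+1$, the activity of level $k$ therefore does not percolate. A long path of disagreements must then stay close to the activity of every level, which is unlikely.

Two points need care. First, sparse objects cannot store an arbitrary state of the next level. They store only its coordinate projections. This is a monotone encoding, and it is exact for isolated points. Second, a perturbation changes the exponent of the seed density. The construction tolerates an interval of exponents, and we keep the exponent in this interval by producing the seeds of level $k$ already at level $k/2$.

\subsection{Related works}

The closest work is \cite{BDM}, which follows Hartarsky's result for absorbing probabilistic cellular automata \cite{Har}. More recently, Campailla and Swart \cite{CS} proved sharpness for a class of additive systems. Exponential convergence was obtained by G{\l}uchowski and Menz \cite{GM} for certain non-monotone systems with added deaths, and by Marcovici and Taati \cite{MT} for positive-rate systems with a stationary Bernoulli measure. For monotone IPS, Holley \cite{Hol} showed that decay faster than $t^{-d}$ implies exponential decay; see also \cite{AH}. Exponential ergodicity of a monotone IPS is stable under small perturbations of bounded range \cite{Hol,CDR}. Corollary \ref{c:main} shows that polynomial ergodicity can be stable too. To our knowledge, it gives the first such example.

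Several ideas in the construction are classical. The use of a tower of simulations inside a noisy automaton is due to G\'acs \cite{Gac}, whose aim was non-ergodicity. Our self-reference with growing scales is in the spirit of \cite{Gac} and of Durand, Romashchenko and Shen \cite{DRS}. Correction by repeated majority votes goes back to von Neumann \cite{vN}, and its hierarchical form to Tsirelson \cite{Tsi}. Our two encodings are simple superimposed codes \cite{KS}. What we add is a simulation that is monotone and is carried by short-lived objects at random positions, so that the whole tower is ergodic. The proof does not rely on the results of these papers.

\subsection{Open questions}

Our construction needs a very large dimension, and we do not know whether sharpness holds in low dimensions, even for $d=1$. It would also be interesting to know whether it holds for reversible monotone IPS.

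\subsection{Organization of the paper}

Section \ref{s:net} defines the networks and their noisy executions. Section \ref{s:ren} shows how an execution of one level yields an execution of the next. Section \ref{s:ips} defines the IPS and proves Theorem \ref{t:main}.

\section{Networks and executions}\label{s:net}

\subsection{Notation and scales}

Let $m=10^4$, $\kappa=5m$ and $n=d-3\kappa-2$, so that $d+1\le1.001n$. We write a \emph{site} as
\[
p=(x,w,y)\in\Z^n\times\Z^{2\kappa}\times\Z^{2+\kappa},\qquad y=(y_1,y_2,y_*),\quad y_*\in\Z^\kappa,
\]
and view each factor as a subgroup of $\Z^d$. Antennas will extend along $x$, memories along $w$, and redundant copies along $y_1,y_2$. The component $y_*$ is used only in Section \ref{s:ips}.

Let $e_1,\dots,e_n$ be the unit vectors of $x$, and $f_1,f_2$ those of $y_1,y_2$. Let $I=\{1,\dots,\lfloor n/2\rfloor\}$ and $J=\{1,\dots,n\}\setminus I$, and write $x=x_I+x_J\in\Z^I\oplus\Z^J$. A \emph{sheet} is the set of sites with a given $y$. A \emph{point} is an element $z=(p,t)$ of $\Z^d\times\Z$. Its components $x,w,y$ and its sheet are those of $p$. Distances are in the supremum norm.

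The scales of level $k$ are
\[
L_k=2^{m^k},\quad G_k=L_{k-1}^2,\quad H_k=G_k^3,\quad W_k=G_k^2L_k,\quad B_k=G_k^6L_k,\quad q_k=2^{-G_{k-1}}.
\]
Throughout, $k\ge k_0$, where $k_0$ is large depending on $d$ and $\lambda$. We usually omit the index $k$, and write $L',G',W',q'$ for the scales of level $k+1$. Note that $G=L^{0.0002}$, $B=L^{1.0012}$, $HW=B/G$ and $G'=L^2$. We will often use the following count.
\begin{itemize}
\item[(C)] A ball of radius $100B$ contains at most $\Lambda:=L^{1.01n}$ points. For at most $L^{0.51n}$ of them, $x_I$ is within $2G$ of a given vector in all but two coordinates. The same holds for $x_J$.
\end{itemize}

\subsection{Networks}

A \emph{network} is a finite set of \emph{wires}, some of which are \emph{inputs}. Every other wire $a$ has two finite \emph{lists} $F_1(a),F_2(a)$ of pairs $(b,v)$, where $b$ is a wire and $v\in\Z^d$ is a \emph{shift}. One should think of a wire as a time-dependent subset of $\Z^d$, updated by the monotone rule
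\begin{equation}\label{e:rule}
a\leftarrow U_1(a)\cap U_2(a),\qquad U_h(a)=\bigcup_{(b,v)\in F_h(a)}(b+v).
\end{equation}
A network has \emph{level $k$} if its inputs are $\sigma_k,\dots,\sigma_{2k}$ and its shifts are \emph{admissible}. This means that each shift is parallel to a coordinate axis and has length at most $2GL$, that shifts along $x$ are multiples of $G$, that shifts along $y_1,y_2$ have length at most $1$, and that there are none along $y_*$. We write $S=\sigma_k$ for the wire of seeds.

Let $\mathcal V$ consist of $0$, the vectors $\pm Ge_i$, and the unit vectors of $w,y_1,y_2$ with both signs. Put $\ell=2G'L'$. For a shift $v$ admissible at level $k+1$, let $0=v_0,v_1,\dots,v_\ell=v$ go straight to $v$ by steps in $\mathcal V$ and then stay there. The \emph{subdivision} of a network of level $k+1$ is defined as follows. For each wire $b$ and admissible $v$, put $b_{v,0}=b$ and add wires $b_{v,r}$, $1\le r\le\ell$, with both lists equal to $\{(b_{v,r-1},v_r-v_{r-1})\}$. In the original lists, replace $(b,v)$ by $(b_{v,\ell},0)$. All shifts of the subdivision lie in $\mathcal V$.

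\subsection{The network $\Pi_k$}

Let $\mathcal A=\{0,\dots,L-1\}^\kappa$ be the set of \emph{addresses}, identified with the binary strings of length $5\log_2L'$. Addresses will name the wires of the subdivision of $\Pi_{k+1}$. For now, suppose we are given \emph{tables} $T_{h,v}\subset\mathcal A^2$ for $h\in\{1,2\}$ and $v\in\mathcal V$, and distinct addresses $\alpha_j$ for $k<j\le2k+2$.

Write $\ad{\beta,\alpha}$ for the vector with $w=(\beta,\alpha)$ and other components zero, and $\ad\alpha=\ad{\alpha,\alpha}$. Let
\[
\sW_1=\{\ad{g,0}:|g|\le L\},\qquad\sW_2=\{\ad{0,g}:|g|\le L\},\qquad\sW=\sW_1+\sW_2 .
\]
For $D\subset\{1,\dots,n\}$, let $\sX_D(r)=\{Gg:g\in\Z^D,\ |g|\le r\}$. We omit $D$ when it is the full set. A \emph{colour} is an integer $\gamma\in\{1,\dots,G\}$, and $o_\gamma=2\gamma G(f_1+f_2)$.

\subsubsection{Stored wires}
For each colour $\gamma$ there is a \emph{flag} $\Phi_\gamma$, and there are \emph{registers} $M_\gamma^{i,u}$ for $1\le i\le n$ and $|u|\le L$. These are the \emph{stored} wires. Their intended meaning is the following. Suppose the simulated wire $\alpha$ contains $p$, and $s=p+o_\gamma-Gg$ is a seed, where $g\in\Z^n$ and $|g|\le L$. Then $s\in\Phi_\gamma$, and $s+\ad\alpha\in M_\gamma^{i,g_i}$ for every $i$.

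To move a family $M=(M^{i,u})$ while keeping this meaning, we use
\[
\Sp_D(M)^{i,u}=\bigcup_{Gg\in\sX_D(2L)}\big(M^{i,u+g_i}+Gg\big),
\]
where $M^{i,u}=\emptyset$ for $|u|>L$.

\subsubsection{Masks}
Let $T\subset\mathcal A^2$ be given by a Boolean circuit whose negations have been pushed to the input bits. Replace each literal or constant by the set $S+\{\ad{\beta,\alpha}:(\beta,\alpha)\in\mathcal A^2\text{ satisfies it}\}$, and replace AND and OR by $\cap$ and $\cup$. The result is the \emph{mask} $[T]$. If $S=\{s\}$, it equals $\{s+\ad{\beta,\alpha}:(\beta,\alpha)\in T\}$. We use the masks of the tables and of the diagonal $\Diag$ of $\mathcal A^2$.

\subsubsection{One cycle}
Below, $v\in\mathcal V$, $\gamma$ is the emitting colour and $\gamma'$ is the receiving colour. Operations on families indexed by $(i,u)$ act on each member. The stored data are first emitted:
\begin{equation}\label{e:emit}
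\Psi_{v\gamma\gamma'}=\Phi_\gamma+v+o_{\gamma'}-o_\gamma+\sX_I(2L),\qquad
\Omega_{v\gamma\gamma'}=\Sp_I(M_\gamma+v+o_{\gamma'}-o_\gamma).
\end{equation}
They are received where a flag meets the antenna of a new seed:
\begin{equation}\label{e:receive}
K_{v\gamma\gamma'}=\Psi_{v\gamma\gamma'}\cap(S+\sX_J(2L)),\qquad
Q_{v\gamma\gamma'}=\Sp_J\big(\Omega_{v\gamma\gamma'}\cap(K_{v\gamma\gamma'}+\sW)\big)\cap[\Diag].
\end{equation}
Let $V^{i,u}_{v\gamma'}$ be the set of sites that belong to $Q^{i,u}_{v\gamma\gamma'}$ for at least $G/2$ colours $\gamma$. We discard incomplete data and apply the tables:
\begin{equation}\label{e:compute}
N^{i,u}_{v\gamma'}=V^{i,u}_{v\gamma'}\cap\bigcap_{i'}\bigcup_{u'}V^{i',u'}_{v\gamma'},\qquad
Y_{h\gamma'}=\bigcup_{v}\Big(\big((N_{v\gamma'}+\sW_2)\cap[T_{h,v}]\big)+\sW_1\Big).
\end{equation}
For $k<j\le2k+2$, put $\bar\jmath=\min(j,2k)$ and $\nu_j=m^{j-\bar\jmath}$. The inputs of the next level are supplied by
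\begin{equation}\label{e:inject}
\begin{gathered}
\Sigma_j=\bigcap_{l=1}^{\nu_j}(\sigma_{\bar\jmath}+2lGf_1),\qquad
\Sigma^{i,u}_{j\gamma'}=\Sigma_j+o_{\gamma'}-Gue_i+\sX_{\{i\}^c}(L),\\
\Gamma^{i,u}_{\gamma'}=\bigcup_j\big((S\cap\Sigma^{i,u}_{j\gamma'})+\ad{\alpha_j}\big).
\end{gathered}
\end{equation}
The new values of the stored wires are
\begin{equation}\label{e:store}
\widetilde M_{\gamma'}=\big((Y_{1\gamma'}\cap Y_{2\gamma'})\cup\Gamma_{\gamma'}\big)\cap[\Diag],\qquad
\widetilde\Phi_{\gamma'}=S\cap\Big(\bigcup_{i,u}\widetilde M_{\gamma'}^{i,u}+\sW\Big).
\end{equation}

\subsubsection{From formulas to wires}
We break these formulas into gates of the form \eqref{e:rule} with admissible shifts. Sums with product sets, including those defining literals, and the operations $\Sp_D$ are performed one axis at a time. Shifts along $y$ are performed by unit steps. In \eqref{e:emit}, the \emph{route} is first $v$, then the steps along $y_1$, then those along $y_2$; the spreading along $I$ comes last. The vote is computed by the usual recursion for ``at least $r$ of the first $\gamma$ sets''. The circuits of the masks will have depth $O(G)$. The total depth is therefore $O(G^2)$, which is less than $H$.

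To give all paths the same length, we make copies $0,\dots,H$ of each gate. Copy $0$ has empty lists, and copy $r$ reads copies $r-1$. For an input or a stored wire, copy $0$ is the wire itself, and copy $r\ge1$ is a \emph{relay} that repeats copy $r-1$. The stored wires are, by definition, the $H$-th copies of $\widetilde M$ and $\widetilde\Phi$. This defines a network of level $k$. A statement about a gate refers to all its copies.

There are three kinds of wires.
\begin{itemize}
\item The \emph{outgoing} wires are the relays of the stored wires and the gates used in \eqref{e:emit}. The \emph{offset} of such a wire is the part of $v+o_{\gamma'}-o_\gamma$ already performed.
\item The \emph{stream} wires are the inputs $\sigma_j$ with $j>k$, their relays, and the gates used to compute the $\Sigma^{i,u}_{j\gamma'}$.
\item All other wires, including $S$ and the stored wires, are \emph{home} wires.
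\end{itemize}
A \emph{home list} is a list of non-stored home wires with shifts along $x_J$ or $w$. By inspection, every home wire other than $S$ has a home list. Its other list is either a home list or a single pair $(b,0)$.

\subsection{Closing the recursion}

\begin{prop}\label{p:fix}
For $k\ge k_0$ there are networks $\Pi_k$ of the above form, with at most $L_k^2$ wires, such that the following holds. The wires of the subdivision of $\Pi_{k+1}$ are named by distinct addresses, $\sigma_j$ has the name $\alpha_j$, and the tables of $\Pi_k$ are
\[
T_{h,v}=\{(\beta,\alpha):(\beta,v)\in F_h(\alpha)\}.
\]
Here the lists are those of the subdivision, and they are empty for inputs and unused addresses.
\end{prop}

\begin{proof}
Fix a universal Turing machine with polynomial overhead. For a program $\mathfrak e$, let $T_{h,v}$ be the set of $(\beta,\alpha)$ such that the machine, running $\mathfrak e$ on $(\mathfrak e,k,h,v,\beta,\alpha)$, accepts within $G$ steps. As a circuit for this set we take the computation tableau, an array of $O(G^2)$ identical cells of depth $O(G)$. Each bit is carried together with its negation, so that only AND and OR gates occur. Call the resulting network $\Pi(\mathfrak e,k)$.

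A wire of $\Pi(\mathfrak e,k)$ is specified by fewer than $100$ indices. At most one of them is a register index $u$, and the others take at most $2G^3$ values. So it has a name of $2\log_2L$ bits. A wire $b_{v,r}$ of the subdivision of $\Pi(\mathfrak e,k+1)$ then has a name of $5\log_2L'$ bits, that is, an address. We fix this naming independently of $\mathfrak e$, which also fixes the $\alpha_j$.

Deciding whether $(\beta,v)\in F_h(\alpha)$ in the subdivision of $\Pi(\mathfrak e,k+1)$ requires only arithmetic on these indices and, for the first row of a tableau, reading a symbol of its input. It does not require running $\mathfrak e$. Hence one program $\mathfrak e_*$ decides this from $(\mathfrak e,k,h,v,\beta,\alpha)$, in time polynomial in $|\mathfrak e|+m^{k+1}$. For $\mathfrak e=\mathfrak e_*$ and large $k$, its running time on the universal machine is less than $G=2^{2m^{k-1}}$. Take $\Pi_k=\Pi(\mathfrak e_*,k)$.
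\end{proof}

\subsection{Executions}

Our networks will obey \eqref{e:rule} only approximately. There will be errors, uncertain delays, and confusion between nearby points. A \emph{jam} (of level $k$) is a pair of points with the same $w$ and $y$, and with $0<|x-x'|<G$.

An \emph{execution} of $\Pi_k$ consists of an integer $1\le\tau\le W$ and of sets of points $E$, $Z$, and $a^-\subset a^+$ for each wire $a$, subject to the three conditions below. The points of $E$ are \emph{errors}. A point $z$ is \emph{safe} if no error within distance $W$ of $z$ has its $y$-component within $1$ of that of $z$. We write $U_h^\pm(a)=\bigcup_{(b,v)\in F_h(a)}(b^\pm+v)$. In (L) and (U), the wire $a$ is not an input.
\begin{itemize}
\item[(L)] If $(p,t)$ is safe and $(p,t-\tau)\in U_1^-(a)\cap U_2^-(a)$, then $(p,t)\in a^-$.
\item[(U)] If $(p,t)\in a^+$ is safe and $h\in\{1,2\}$, then either $(p,t')\in U_h^+(a)$ for some $|t'-t|\le W$, or $U_h^+(a)$ contains a jam in the sheet of $p$, within distance $W$ of $(p,t)$.
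\item[(Z)] Within distance $W$ of any $z\in Z$, there is an error, or a jam of some $b^+$, or a point of some $b^+$ whose $x$-component differs from that of $z$ in at most one coordinate.
\end{itemize}
The sets $E$ and $\sigma_j^\pm$, $k\le j\le2k$, form the \emph{environment} of the execution. The set $Z$ is where paths of disagreement will be allowed to go.

\section{Renormalization}\label{s:ren}

In this section we fix an execution of $\Pi_k$. All arguments before Section \ref{s:prob} are deterministic.

\subsection{Confinement}

A \emph{collision} is a pair of points of $S^+$ in the same sheet, at distinct sites, with $|x_I-x'_I|<G$ or $|x_J-x'_J|<G$. Given a ball, let $\hat S$ be the set of sites of the points of $S^+$ in the ball. A sheet is \emph{error-free} if no error in the ball has its $y$-component within $1$ of that of the sheet. It is \emph{clean} if, in addition, it contains no collision in the ball.

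\begin{lem}\label{l:shape}
Take a ball of radius $r\ge2B$. The following holds in the concentric ball of radius $r-B$.
\begin{itemize}
\item[(a)] In a clean sheet, for a home wire $a$, the sites of $a^+$ lie in $\hat S+G\Z^J+\Z^{2\kappa}$. So do those of $U_h^+(a)$ if $F_h(a)$ is a home list. The sites of $[T]^+$ have the form $s+\ad{\beta,\alpha}$ with $s\in\hat S$ and $(\beta,\alpha)\in T$. Those of $\widetilde M^+$ have the form $s+\ad\alpha$, and those of $\widetilde\Phi^+$ lie in $\hat S$.
\item[(b)] Let $a$ be an outgoing wire with offset $\omega$. In a sheet that its route reaches from a clean sheet through error-free sheets, the sites of $a^+$ and $U_h^+(a)$ lie in $\hat S+\omega+G\Z^I+\Z^{2\kappa}$.
\item[(c)] In these sheets, the sets in (a) and (b) contain no jam.
\end{itemize}
\end{lem}

\begin{proof}
Consider a jam with sites in $\hat S+G\Z^J+\Z^{2\kappa}$. Its two $x$-components are not congruent modulo $G$, so they come from distinct sites of $\hat S$. These satisfy $|x_I-x_I'|<G$, so they give a collision. The same argument applies to $\hat S+\omega+G\Z^I+\Z^{2\kappa}$. Thus each of the stated inclusions implies (c) for the set concerned.

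We prove (a) by induction on the copy number, reducing the radius by $2W$ at each step. The inclusion holds for $S^+$. If it holds for the wires of a home list $F_h(a)$, it holds for $U_h^+(a)$. This set then has no jam, and (U) gives the inclusion for $a^+$. The same induction along the gates of a mask gives the claim on $[T]^+$, because a site of $\hat S$ in a clean sheet is determined by its $x$-component. The claims on $\widetilde M$ and $\widetilde\Phi$ follow from the intersections with $[\Diag]$ and $S$ in \eqref{e:store}.

In particular, the stored wires have their sites in $\hat S+\Z^{2\kappa}$. Starting from this, the same induction proves (b). The radius has been reduced by at most $4HW\le B$.
\end{proof}

When jams are excluded, (U) leads from a safe point $(p,t)\in a^+$ to a pair $(b,v)\in F_h(a)$ and a point $(p-v,t')\in b^+$. We call this \emph{tracing}. Tracing through $2H$ gates moves a point by at most $2HW\le B$.

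\subsection{Decoding}

Let $\alpha$ be a wire of the subdivision of $\Pi_{k+1}$, and let $z=(p,t)$. For a colour $\gamma$ and $g\in\Z^n$, write $s=p+o_\gamma-Gg$.
\begin{itemize}
\item The colour $\gamma$ \emph{holds} $(\alpha,z)$ if, for some $|g|\le L$, we have $(s,t)\in\Phi_\gamma^-$ and $(s+\ad\alpha,t)\in(M_\gamma^{i,g_i})^-$ for all $i$.
\item The colour $\gamma$ \emph{reports coordinate $i$} of $(\alpha,z)$ if, for some $|g|\le3L$ with $|g_i|\le L$, the site $s$ is in $\Phi_\gamma^+$ and $s+\ad\alpha$ is in $(M_\gamma^{i,g_i})^+$, each at some time within $B$ of $t$.
\end{itemize}
Let $\alpha^-$ be the set of $z$ such that at least $3G/4$ colours hold $(\alpha,z)$. Let $\alpha^+$ be the set of $z$ such that each coordinate of $(\alpha,z)$ is reported by at least $G/4$ colours. Then $\alpha^-\subset\alpha^+$.

Write $p=(x,w,y)$. The colour $\gamma$ is \emph{sound at $z$} if the ball of radius $5B$ around $z$ contains
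\begin{itemize}
\item no error with $|y_1'-y_1-2\gamma G|\le2$ or $|y_2'-y_2-2\gamma G|\le2$, where $y'$ is the $y$-component of the error;
\item no collision in a sheet within distance $1$ of that of $p+o_\gamma$.
\end{itemize}
It is \emph{good at $z$} if, moreover, $S^-$ meets $(p+o_\gamma+\sX(L))\times\{t-H\tau\}$.

If $\gamma$ and $\gamma'$ are sound at $z$ and $v\in\mathcal V$, then the sheets of $p-v+o_\gamma$ and $p+o_{\gamma'}$ are clean for this ball. The route between them is error-free, since it first keeps its second $y$-coordinate equal to $y_2+2\gamma G$, and then its first equal to $y_1+2\gamma'G$. So Lemma \ref{l:shape} applies along it.

\begin{lem}\label{l:trace}
Suppose that $\gamma'$ is sound at $z=(p,t)$, and that fewer than $G/8$ colours are not. Let $(p',t')\in(\widetilde M_{\gamma'}^{i,u})^+$ lie in the sheet of $p+o_{\gamma'}$, within distance $2B$ of $z$. Write $p'=s'+\ad\alpha$, where $s'$ is the unique site of $\hat S$ with the same $x$ and $y$ as $p'$. Then one of the following holds.
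\begin{itemize}
\item[(i)] We have $\alpha=\alpha_j$ for some $j$, and $s'$ is in $(\Sigma_{j\gamma'}^{i,u})^+$ at a time within $B$ of $t'$.
\item[(ii)] For each $h\in\{1,2\}$, there are $(\beta,v)\in F_h(\alpha)$ and $g\in\Z^n$, with $|g|\le L$ and $g_i=u$, such that $(s'-o_{\gamma'}+Gg-v,t')\in\beta^+$.
\end{itemize}
\end{lem}

\begin{proof}
We trace, using Lemma \ref{l:shape}. All memberships below are in upper sets, at times within $B$ of $t'$. By \eqref{e:store}, the site $p'$ is in $\Gamma_{\gamma'}^{i,u}$ or in both $Y_{h\gamma'}^{i,u}$. The first case gives (i), by uniqueness of $s'$.

In the second case, fix $h$. The masks in \eqref{e:compute} and \eqref{e:receive} give $v$ and $\beta$ such that $(\beta,\alpha)\in T_{h,v}$ and $s'+\ad\beta$ is in $N_{v\gamma'}^{i,u}$. By definition of $N$, there is $g$, with $|g|\le L$ and $g_i=u$, such that $s'+\ad\beta$ is in $V_{v\gamma'}^{i',g_{i'}}$ for every $i'$. Put $p^*=s'-o_{\gamma'}+Gg-v$ and fix $i'$. At least $G/2-G/8\ge G/4$ sound colours $\gamma$ have $s'+\ad\beta$ in $Q_{v\gamma\gamma'}^{i',g_{i'}}$. It suffices to show that each of them reports coordinate $i'$ of $(\beta,(p^*,t'))$.

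Tracing \eqref{e:receive} and \eqref{e:emit} gives $g'\in\Z^n$, with $|g'|\le2L$, such that
\[
s'+\ad\beta-Gg'_J\ \text{ is in }\ K_{v\gamma\gamma'}+\sW,\qquad s+\ad\beta\ \text{ is in }\ M_\gamma^{i',\,g_{i'}+g'_{i'}},
\]
where
\[
s=s'-Gg'-v-o_{\gamma'}+o_\gamma=p^*+o_\gamma-G(g+g').
\]
Since $|g+g'|\le3L$, it remains to show that $s$ is in $\Phi_\gamma$.

The wire $K_{v\gamma\gamma'}$ contains a site with the same $x$ and $y$ as $s'-Gg'_J$. This site lies in the receiving antenna of a seed with the same $x_I$ as $s'$. As there is no collision, that seed is $s'$, and so the site is $s'-Gg'_J$ itself. Tracing it through $\Psi_{v\gamma\gamma'}$ gives a site $s_0$ in $\Phi_\gamma$, hence in $\hat S$, with the same $x_J$, $w$ and $y$ as $s$. On the other hand, $s+\ad\beta$ is in a register, so some site of $\hat S$ has the same $x$ and $y$ as $s$. As there is no collision, this site is $s_0$. Thus $s_0=s$.
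\end{proof}

\subsection{The execution of the next level}

Two points are \emph{remote} if their sites are at distance at least $G$ or their times differ by more than $3W$. A \emph{near miss} is a pair of remote points of $S^+$ whose components $x_I$ are within $2G$ in all but two coordinates. A \emph{defect} is an error, a point of $\sigma_j^+$ with $j>k$, a collision, or a near miss. A point is \emph{defective} if the ball of radius $40B$ around it contains a defect.

Let $E'$ be the set of points $z$ for which at least one of the following holds:
\begin{itemize}
\item at least $G/8$ colours are not good at $z$;
\item some sequence of defective points, with steps at most $2B$, starts at $z$ and reaches distance at least $L^{3/2}$ from $z$.
\end{itemize}
Let $Z'=E'\cup\bigcup_\alpha\alpha^+$, where $\alpha$ ranges over the wires of the subdivision, and let $\tau'=(\ell+1)H\tau$.

We next define the inputs. Let $E''$ be the union of $E'$ and the $5B$-neighbourhood of $E$. Fix $k<j\le2k+2$ and $z=(p,t)$. For $1\le l\le\nu_j$, put $p_l=p-2lGf_1$. Let $\hat\sigma_l(z)$ be the set of sites of the points of $\sigma_{\bar\jmath}^+$ that lie in the sheet of $p_l$, within distance $5B$ of $z$. We set
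\begin{align*}
z\in(\sigma_j')^-&\iff z\notin E''\text{ and }(p_l,t-H\tau)\in\sigma_{\bar\jmath}^-\text{ for all }l,\\
z\in(\sigma_j')^+&\iff z\in E'',\text{ or for all }l\text{ we have }p_l\in\hat\sigma_l(z)\text{ or }|\hat\sigma_l(z)|\ge2.
\end{align*}
The new environment $(E',(\sigma_j')^\pm)$ depends only on $\tau$ and the old environment. To each non-input wire of $\Pi_{k+1}$ we assign the sets $\alpha^\pm$ of its address.

\begin{prop}\label{p:step}
These data form an execution of $\Pi_{k+1}$.
\end{prop}

\begin{proof}
Steps 1 to 3 concern the subdivision, with the decoded sets $\alpha^\pm$.

\emph{Step 1. If $z=(p,t)\notin E'$ and $(p,t-H\tau)\in U_1^-(\alpha)\cap U_2^-(\alpha)$, then $z\in\alpha^-$.}

Let $\gamma'$ be good at $z$. Choose $s'=p+o_{\gamma'}-Gg'$ with $|g'|\le L$ and $(s',t-H\tau)\in S^-$. Fix $h$, and choose $(\beta,v)\in F_h(\alpha)$ with $(p-v,t-H\tau)\in\beta^-$. More than $G/2$ colours $\gamma$ hold this point and are good at $z$. For such a colour, let $s=p-v+o_\gamma-Gg$ be the holding site. Then
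\[
s'=s+v+o_{\gamma'}-o_\gamma+G(g-g'),\qquad|g-g'|\le2L .
\]
We apply (L) along the formulas, using copy $r$ at time $t-(H-r)\tau$. All points involved lie on the route from the sheet of $s$ to that of $s'$, so they are safe. By \eqref{e:emit} and \eqref{e:receive}, the site $s'-G(g-g')_J$ enters $K_{v\gamma\gamma'}$, and $s'+\ad\beta$ enters $Q_{v\gamma\gamma'}^{i,g_i'}$ for every $i$. Hence $s'+\ad\beta$ enters $V_{v\gamma'}^{i,g'_i}$ and $N_{v\gamma'}^{i,g'_i}$. Passing through $s'+\ad{\beta,\alpha}$ in \eqref{e:compute}, the site $s'+\ad\alpha$ enters $Y_{h\gamma'}^{i,g_i'}$. This is true for both $h$, so $\gamma'$ holds $(\alpha,z)$ by \eqref{e:store}. More than $3G/4$ colours are good, so $z\in\alpha^-$.

\emph{Step 2. If $\alpha$ is not an input and $z\in\alpha^+\setminus E'$, then for all $h$ and $i$, the set $U_h^+(\alpha)$ has a point within distance $B$ of $z$ with the same $w$, $y$ and $x_i$ as $z$.}

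Since $G/4>G/8$, some sound colour $\gamma'$ reports coordinate $i$, through a site $s'=p+o_{\gamma'}-Gg^0$. This site carries a flag, so it lies in $\hat S$. Apply Lemma \ref{l:trace} with $u=g_i^0$. Case (ii) holds, and gives a point of $U_h^+(\alpha)$ at the site $p+G(g-g^0)$, with $g_i=g_i^0$ and $|g-g^0|\le4L$.

\emph{Step 3. We have $(\sigma_j')^-\subset\alpha_j^-$ and $\alpha_j^+\subset(\sigma'_j)^+$.}

If $z\in(\sigma_j')^-$, there is no error near $z$. By (L), \eqref{e:inject} and \eqref{e:store}, every good colour holds $(\alpha_j,z)$.

Now let $z\in\alpha_j^+\setminus E''$, and suppose $|\hat\sigma_l(z)|\le1$ for some $l$. Follow the $l$-th branch of \eqref{e:inject}, starting from the sheet of $p_l$. By induction using (U), the $x$-components met at each gate are congruent modulo $G$, so no jam occurs. Hence, in the sheet of $p+o_{\gamma'}$ and within $4B$ of $z$, the sites of $(\Sigma_{j\gamma'}^{i,u})^+$ lie in
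\[
\hat\sigma_l(z)+2lGf_1+o_{\gamma'}-Gue_i+\sX_{\{i\}^c}(L).
\]
For each $i$, apply Lemma \ref{l:trace} as in Step 2. The lists of $\alpha_j$ are empty, so case (i) holds. It follows that $\hat\sigma_l(z)$ is not empty, and that its element has the same $w$ and $x_i$ as $p$. This is true for all $i$, so the element is $p_l$. Thus $z\in(\sigma_j')^+$.

\emph{Step 4. Removing the subdivision.}

Note that $\tau'\le(\ell+1)B\le W'/2$. Let $z=(p,t)$ be safe at level $k+1$. Every point at which we use Step 1 or 2 below is within $W'$ of $z$ and has its $y$-component within $1$ of that of $z$. So it is not in $E'$. Condition (L) follows from Step 3 and $\ell+1$ applications of Step 1.

For (U), let $z\in a^+$, let $F$ be a list of $a$ in $\Pi_{k+1}$, and put $U=\bigcup_{(b,v)\in F}(b^++v)$. Let $\Xi$ be the set of $x$-components of the points of $U$ that are within $W'/2$ of $z$ and have the same $w,y$ as $z$. If the jam alternative fails, distinct elements of $\Xi$ are at least $G'>2B$ apart. We claim that, for $(b,v)\in F$, any point $z'$ of $b_{v,r}^++v-v_r$ that is within $(\ell+1-r)B$ of $z$ and has the same $w,y$ as $z$ has its $x$-component in $\Xi$.

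For $r=0$ this is clear, using Step 3 if $b$ is an input. For $r\ge1$, Step 2 and the induction hypothesis give, for each $i$, an element of $\Xi$ that is within $B$ of $x(z')$ and has the same $i$-th coordinate. These $n$ elements are within $2B$ of each other. So they coincide, and they equal $x(z')$. This proves the claim. The same argument, applied once more to the wire $a$ at $z$, gives $x(z)\in\Xi$. This is the first alternative of (U).

Condition (Z) is trivial if $z$ is within $W'$ of $E'$ or lies in the upper set of a wire of $\Pi_{k+1}$. Otherwise $z\in b_{v,r}^+$ for some $b,v,r$. The same induction with $U=b^++v_r$ then shows that, within distance $W'$ of $z$, the set $b^+$ has a jam or a point at the site $p-v_r$. Since $v_r$ is parallel to an axis, (Z) follows.
\end{proof}

\subsection{Trails}

A \emph{trail} of an execution is an unbounded sequence $z_0,z_1,\dots$ in $Z$, with steps at most $2B$, such that for each $r$ at least one of the following holds:
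\begin{itemize}
\item $|x_I(z_{r+1})-x_I(z_r)|\le G$;
\item within distance $W$ of $z_r$ there is an error, or a point of $b^+$ for a stored, outgoing or stream wire $b$.
\end{itemize}

\begin{lem}\label{l:trail}
If the execution of $\Pi_k$ has a trail starting at $z_0$, then the execution of $\Pi_{k+1}$ has a trail starting within distance $G'/3$ of $z_0$.
\end{lem}

\begin{proof}
It suffices to show that every $z_r$ is within $G'/3$ of $Z'$. Indeed, the nearest points of $Z'$ then form an unbounded sequence with steps at most $G'$, which is a trail. By shifting the indices, we need only consider $z_0$. Suppose $Z'$ has no point within $G'/3$ of $z_0$. We show that every $z_r$ within $L^{3/2}+2B$ of $z_0$ is defective. This gives $z_0\in E'\subset Z'$, a contradiction.

Suppose such a $z_r$ is not defective. By (U), the upper sets of the stream wires are empty within $39B$ of $z_r$. If some $(\widetilde M_{\gamma'}^{i,u})^+$ had a point $(p',t')$ within $30B$ of $z_r$, Lemma \ref{l:trace} would apply at $(p'-o_{\gamma'},t')$. Case (i) is excluded, and case (ii) would give a point of $Z'$ within $31B$ of $z_r$, hence within $G'/3$ of $z_0$. So there is no such point. By (U), the upper sets of all stored and outgoing wires are therefore empty within $28B$ of $z_r$.

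Follow the trail from $z_r$ until it first reaches distance $10B$ from $z_r$. Let $z_l$ be a point of this stretch. By (Z), Lemma \ref{l:shape} and tracing along home lists, there is $\zeta_l\in S^+$ within $2B$ of $z_l$ whose $x_I$ agrees with that of $z_l$ in all but one coordinate. Along the stretch, the first alternative in the definition of a trail holds. So $x_I(\zeta_l)$ and $x_I(\zeta_{l+1})$ are within $G$ in all but two coordinates.

The last $\zeta_l$ is at distance at least $6B$ from $\zeta_r$. Hence there is a first $l$ for which $\zeta_l$ and $\zeta_r$ are remote. The sites of $\zeta_{l-1}$ and $\zeta_r$ are within $G$, so $(\zeta_r,\zeta_l)$ is a near miss. This contradicts the choice of $z_r$.
\end{proof}

\subsection{Bounds on the environment}\label{s:prob}

Suppose now that the environment is a function of independent random variables indexed by the points, which we call the \emph{noise}. Define
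\[
\eta_{k_0,j}=0.01,\qquad\eta_{k+1,j}=\eta_{k,\bar\jmath}+3m^{k-\bar\jmath},\qquad\rho_{k,j}^\pm=L_j^{(-0.9\pm\eta_{k,j})n},
\]
where $\bar\jmath=\min(j,2k)$ as before. When the recursion is unwound, the second index first stays equal to $j$, and afterwards equals twice the level. Each of these two stages contributes at most $3\sum_{r\ge1}m^{-r}$. Hence $\eta_{k,j}\le0.02$ for all $k\le j\le2k$.

An environment of level $k$ is \emph{regular} if the following holds.
\begin{itemize}
\item[(E)] The event $\{z\in E\}$ is determined by the noise within distance $3B$ of $z$. Given $r\le G$ points whose $y_1$-coordinates, or whose $y_2$-coordinates, are pairwise at least $G$ apart, the probability that all are errors is at most $q^r$.
\item[(S)] The events $\{z\in\sigma_j^\pm\}$ are determined by the noise within $G/3$ of $z$ in space and $W$ in time. For points $z,z'$ at distinct sites of the same sheet,
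\[
\P(z\in\sigma_j^-)\ge\rho_{k,j}^-,\qquad\P(z\in\sigma_j^+)\le\rho_{k,j}^+,\qquad\P(z,z'\in\sigma_j^+)\le(\rho_{k,j}^+)^2 .
\]
\end{itemize}

In a regular environment, remote points belong to $S^+$ independently. So by (C) and (S), a ball of radius $100B$ contains a collision or a near miss with probability at most $3L^{(1.01+0.51-1.76)n}$. The other defects are much less likely. Therefore
\begin{equation}\label{e:defect}
\P(\text{a given ball of radius $100B$ contains a defect})\le L^{-n/5}.
\end{equation}

\begin{prop}\label{p:reg}
If the environment of level $k$ is regular, so is the environment of level $k+1$.
\end{prop}

\begin{proof}
The new events at $z$ are determined by the noise within distance $L^{3/2}+50B\le G'/3$ of $z$. This gives the locality statements, and reduces (E) to the bound $\P(z\in E')\le q'=2^{-G}$.

A colour can fail to be good for three reasons: an error with the prescribed $y_1$, an error with the prescribed $y_2$, or a problem with seeds (a collision, or no point of $S^-$). If $G/8$ colours fail, then at least $G/24$ fail for the same reason. By (E), this has probability at most $2^G(\Lambda q)^{G/24}$ for each of the first two reasons. By (S), the third reason occurs independently for different colours, with probability at most
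\[
L^{-n/5}+\exp(-L^nL^{-0.92n})\le1/L .
\]
It thus contributes at most $2^GL^{-G/24}$. The sum of the three terms is at most $2^{-G}/2$.

Next, tile space-time by cubes of side $2B$. A sequence as in the definition of $E'$ gives a self-avoiding path of at least $L^{0.4}$ touching cubes, starting at the cube of $z$, each containing a defective point. These events on cubes have a bounded range of dependence, and probability at most $L^{-n/5}$ by \eqref{e:defect}. A union bound over paths gives probability at most $\exp(-L^{0.4})\le2^{-G}/2$. This proves (E).

For (S), note that $\P(z\in E'')\le q'+\Lambda q\le L_{2k+2}^{-3n}$, because $G_{k-1}$ grows faster than $m^{2k}$. Write $\rho^\pm=\rho^\pm_{k,\bar\jmath}$. By the recursion for $\eta$,
\[
\rho_{k+1,j}^\pm=(L^{\pm3n}\rho^\pm)^{\nu_j}.
\]
The $l$-th condition in the definition of $(\sigma'_j)^+$ has probability at most $\Lambda\rho^++(\Lambda\rho^+)^2\le2\Lambda^2\rho^+$. For two points at distinct sites of one sheet, it holds at both with probability at most $3(\Lambda\rho^+)^2\le(2\Lambda^2\rho^+)^2$. Different values of $l$ concern sheets at least $2G$ apart, so they are independent. Since $4\Lambda^2\le L^{3n}$, both upper bounds follow. Likewise,
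\[
\P(z\in(\sigma_j')^-)\ge(\rho^-)^{\nu_j}-L_{2k+2}^{-3n}\ge\rho_{k+1,j}^- .\qedhere
\]
\end{proof}

\section{The particle system}\label{s:ips}

Until Section \ref{s:proof}, we take $k=k_0$. Put $\Delta=\lambda/(2H)$ and $\theta=\lambda\Delta/4$.

\subsection{Definition of the rates}

For each non-input wire $a$ of $\Pi_k$, choose a set $P_a$ of $L$ vectors of $\{0,\dots,G-1\}^\kappa$, in the directions of $y_*$. We require that these sets be disjoint and that their union be a Sidon set: the differences $\pi-\pi'$ of distinct elements are all distinct. A greedy choice works, since we need at most $L^3$ vectors and $G^\kappa=L^{10}$. For the inputs, let $P_{\sigma_j}=\{rf_1:1\le r\le0.9nm^j\}$. The \emph{support} of a pair $(a,p)$ is $p+P_a$.

Fix a configuration. A pair $(\sigma_j,p)$ is \emph{on} if all spins of its support equal $1$. For a non-input wire $a$, the pair $(a,p)$ is \emph{on} if the fraction of ones in its support is at least $\frac12+\theta$.

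A \emph{guard} of $(a,p)$ is a pair $(\sigma_j,p')$, with $|p'-p|\le B$ and $y'_*=y_*$, such that
\begin{itemize}
\item $j=k$ and $x'_I=x_I$, if $a$ is a home wire;
\item $j=k$ and $|x'_J-x_J|\le G$, if $a$ is an outgoing wire;
\item $j>k$, if $a$ is a stream wire.
\end{itemize}
For a non-input wire $a$, the pair $(a,p)$ \emph{fires} if one of its guards is on and, for each $h$, there is $(b,v)\in F_h(a)$ such that $(b,p-v)$ is on. A site is \emph{driven} if it lies in the support of a firing pair. We set
\[
c_1=\tfrac12+\lambda\mathbf 1_{\{0\text{ is driven}\}},\qquad c_0=1-c_1 .
\]
These rates are monotone and have range $R=B+2G$.

\subsection{Graphical construction}

Each site carries two independent Poisson processes on $\R$: \emph{ordinary} rings at rate $1$, and \emph{extra} rings at rate $8\varepsilon$. Each ring has an independent uniform mark in $[0,1]$. The constant $\varepsilon>0$ is chosen small after $k_0$ is fixed. \emph{Slot $t$} is the interval $[t\Delta,(t+1)\Delta)$, and the noise at the point $(p,t)$ consists of the marked rings at $p$ in slot $t$. We discard the null event that two rings are simultaneous or that a ring occurs at a multiple of $\Delta$.

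A \emph{trajectory} is a path $(X_s)_{s\in\R}$ in which a spin changes only at the rings of its site. At an ordinary ring, the spin becomes $1$ if the mark is at most $\frac12$, or if it is at most $\frac12+\lambda$ and the site is driven. Otherwise it becomes $0$. At an extra ring, the new spin is arbitrary.

We now define an environment of level $k_0$. In the conditions for a point $(p,t)$, only the rings in the window $[t\Delta-G^2,(t+1)\Delta]$ are considered, except for the interval of length $\lambda$ in the definition of $\sigma_j^-$.

We put $(p,t)\in\sigma_j^-$ if, at each site of $p+P_{\sigma_j}$, the last ring before $t\Delta$ exists and is ordinary with mark at most $\frac12$, and there is no ring in $[t\Delta,t\Delta+\lambda]$. We put $(p,t)\notin\sigma_j^+$ if, at some site of $p+P_{\sigma_j}$, the last ring before $t\Delta$ exists and is ordinary with mark larger than $\frac12+\lambda$, and there is no ring in slot $t$. All other points belong to $\sigma_j^+$.

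Call $\pi\in P_a$ \emph{exposed} at $(p,t)$ if, for some non-input wire $a'$ and some $\pi'\in P_{a'}\setminus\{\pi\}$, the pair $(a',p+\pi-\pi')$ has a guard $(\sigma_j,p')$ with $p'$ in $\sigma_j^+$ at a time within $W$ of $t$. We put $(p,t)\in E$ if one of the following holds for some non-input wire $a$.
\begin{itemize}
\item[(1)] Some site of $\{p\}\cup(p+P_a)$ has no ring in $[t\Delta-G^2,t\Delta]$, or has an extra ring in the window.
\item[(2)] At some time in slot $t$, the fraction of sites of $p+P_a$ whose last mark is at most $\frac12$ differs from $\frac12$ by more than $\theta/3$.
\item[(3)] At some time in slot $t$, the fraction of sites of $p+P_a$ whose last ring lies in slot $t-1$ and has its mark in $(\frac12,\frac12+\lambda]$ is less than $2\theta$.
\item[(4)] More than a fraction $\theta/3$ of the elements of $P_a$ are exposed at $(p,t)$.
\end{itemize}

\begin{lem}\label{l:reg0}
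This environment is regular.
\end{lem}

\begin{proof}
The locality statements hold because $G^2/\Delta\le W/2$. Each site of $p+P_{\sigma_j}$ meets the requirement for $\sigma_j^-$ with probability at least $\frac12-\lambda$, and the requirement for $\sigma_j^+$ with probability at most $\frac12+2\lambda$, independently of the others. Distinct sites of one sheet give disjoint supports. Since $2^{-0.9nm^j}=L_j^{-0.9n}$ and $\lambda\le10^{-3}$, (S) follows.

For (E), it suffices to show that $\P(z\in E)\le q^G$. Fix $a$. Event (1) has probability at most $3Le^{-G^2}$ if $\varepsilon$ is small.

At a fixed time, the fractions in (2) and (3) are averages of $L$ independent indicators. The first has mean within $e^{-G^2}$ of $\frac12$, and the second has mean at least $3\theta$. Cut the slot into $O(1/\theta)$ intervals of length at most $\theta/100$. Apply Hoeffding's inequality at their endpoints, and to the fraction of sites that ring in each interval. Since $\theta\ge L^{-0.01}$, events (2) and (3) have probability at most $e^{-\sqrt L}$.

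By (C) and (S), each $\pi$ is exposed with probability at most $L^3L^{-n/3}\le\theta/6$. This event depends only on the rings at sites whose last component is $y_*+\pi-\pi'$ for some $\pi'\ne\pi$. By the Sidon property, these events are independent for different $\pi$. Hence (4) also has probability at most $e^{-\sqrt L}$.

Summing over at most $L^2$ wires gives $\P(z\in E)\le e^{-G^2/2}\le q^G$.
\end{proof}

Let $\mathcal X$ be a set of one or two trajectories for the same rings, and put $\tau=1$. For a non-input wire $a$, let $a^+$ be the set of $(p,t)$ such that $(a,p)$ is on at some time of slot $t$, in some trajectory of $\mathcal X$. Let the sets $a^-$ be the smallest ones that satisfy (L), given the environment. Let $Z$ consist of $E$ and of the points $(p,t)$ such that some $(a,p)$ fires during slot $t$, in some trajectory of $\mathcal X$.

\begin{lem}\label{l:exec0}
For any locally finite set of rings, these data form an execution of $\Pi_{k_0}$.
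\end{lem}

\begin{proof}
If $(\sigma_j,p)$ is on at some time of slot $t$, then $(p,t)\in\sigma_j^+$. So for every wire $b$, a pair $(b,p)$ that is on during slot $t$ gives a point $(p,t)\in b^+$. A firing pair $(a,p)$ needs some $(b,p-v)$ to be on, and (Z) follows.

For (U), let $(p,t)\in a^+\setminus E$. Suppose that, in a trajectory where $(a,p)$ is on during slot $t$, this pair does not fire in the window. A one in its support then has last mark at most $\frac12$, or was driven by another pair at its last ring. In the second case it corresponds to an exposed element of $P_a$. So the fraction of ones is at most $\frac12+2\theta/3$, a contradiction. Hence $(a,p)$ fires in the window, which gives the first alternative of (U).

It remains to show that $a^-\subset a^+$. We prove by induction on the derivation of $(p,t)\in a^-$ that $(a,p)$ is on throughout slot $t$, in every trajectory. If $(p',t')\in\sigma_j^-$, then $(\sigma_j,p')$ is on throughout the slots $t',\dots,t'+2H-1$. This covers the inputs.

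For another wire $a$, follow one branch of the derivation backward. For a home wire, follow home lists. For an outgoing wire, go back to a stored wire, and then through $[\Diag]$ or $S$ in \eqref{e:store}. For a stream wire, take any branch. In at most $2H$ steps we reach a point $(p',t')\in\sigma_j^-$ such that $(\sigma_j,p')$ is a guard of $(a,p)$. This guard is on throughout slot $t-1$. Together with the induction hypothesis, this shows that $(a,p)$ fires throughout slot $t-1$. Since $(p,t)\notin E$, the fraction of ones in its support is at least $\frac12-\theta/3+2\theta$ throughout slot $t$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:proof}

Let $c'$ be monotone, of finite range, with $\|c'-c\|\le\varepsilon$. Since $\frac13\le c_i\le\frac23$, we can write $c'_i/(1-3\varepsilon)=c_i+\tilde c_i$ with $0\le\tilde c_i\le4\varepsilon$. After this constant time change, the IPS is realized by our rings: an extra ring uses its mark to set the spin to $i$ with probability $\tilde c_i/(8\varepsilon)$, and otherwise does nothing. We write $\delta$ for the function $\delta_{c'}$ after the time change. The slot length $\Delta$ keeps its value.

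Fix a large $k>k_0$ and delete all rings before time $-L_k^2$. A process started at that time, and constant before it, is a trajectory. By Lemma \ref{l:exec0} and Proposition \ref{p:step}, one or two such processes give an execution of every level. Its level-$k$ environment agrees, within distance $100B_k$ of the origin, with the one built from the undeleted noise. The latter is regular, by Lemma \ref{l:reg0} and Proposition \ref{p:reg}.

\subsubsection{Upper bound}
Assume that $c'$ has range $R$. Let $\mathcal X$ consist of the processes started from $\mathbf 1$ and $\mathbf 0$, and suppose that they disagree at the origin at time $0$. We construct a trail of level $k_0$. In this construction, scales refer to level $k_0$.

Suppose the processes disagree at a site $p$ just before time $s$. Let $s'<s$ be the last ring at $p$, with $s'=-\infty$ if there is none. List the points $(p,t)$ with $s'+G^2<t\Delta<s$, by decreasing $t$. They are errors, by (1). If $s'=-\infty$, the sequence is complete. Otherwise there are two cases.
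\begin{itemize}
\item The ring is extra. We list the error $(p,\lfloor s'/\Delta\rfloor)$. Just before $s'$, the processes disagree at a site within distance $R$ of $p$.
\item The ring is ordinary. Then some pair $(a,p')$ whose support contains $p$ fires in exactly one of the processes just before $s'$. We list $(p',\lfloor s'/\Delta\rfloor)\in Z$. Just before $s'$, the processes disagree in the support of a guard of $(a,p')$, or in that of a pair $(b,p'-v)$ with $(b,v)$ in a list of $a$.
\end{itemize}
We continue from the new disagreement. The resulting sequence lies in $Z$, has steps at most $2B$, and starts within $W$ of the origin. It is unbounded, since the rings are locally finite.

It remains to check the last condition of a trail at the points $(p',\lfloor s'/\Delta\rfloor)$. Recall that the $x$-component is constant on a support. If $a$ is a home wire, its guards and shifts preserve $x_I$, so the next point has the same $x_I$. Otherwise, $a$ reads a stored, outgoing or stream wire, which is on within distance $W$ because $(a,p')$ fires. So the sequence is a trail.

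We return to the scales of level $k$. By Lemma \ref{l:trail}, the execution of level $k$ has a trail that starts within distance $G$ of the origin. Apply (Z) at its first point, and then Lemma \ref{l:shape}. If the ball of radius $100B$ around the origin contains no defect, the stream wires are empty near the origin and there are no jams. The ball then contains a point of $S^+$ for which $x_I$ or $x_J$ is within $2G$ of $0$ in all but one coordinate. By \eqref{e:defect}, (C) and (S),
\[
\delta(L_k^2)\le L_k^{-n/5}+2L_k^{(0.51-0.88)n}\le L_k^{-n/10}.
\]
Since $\delta$ is non-increasing and $L_{k+1}=L_k^m$, we get $\delta(t)\le t^{-n/(20m)}$ for large $t$. This proves (i).

\subsubsection{Lower bound}
Now let $c'$ have any finite range, and let $\mathcal X$ consist of a single process $X$. For a non-input wire $a$ of level $k$, the event $\{z\in a^+\}$ is determined by $X$ on the sites and slots within distance $G_k$ of $z$. This holds at level $k_0$ by definition. It passes to the next level because decoding reads only stored wires, within distance $B$.

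Let $S_1,S_2$ be the first two relays of $S$ in $\Pi_k$, and consider the events
\[
\mathcal E_1=\{(0,0)\in S_1^+\},\qquad\mathcal E_2=\{(0,\tau)\in S_2^+\}.
\]
By (L), both occur if $(0,-\tau)\in S^-$ and there is no error within $B$ of the origin. Hence $\P(\mathcal E_1\cap\mathcal E_2)\ge\frac12L^{-0.92n}$. By (U), each of them requires, within $B$ of the origin, an error, a jam of $S^+$, or a point of $S^+$ at the site $0$. Each thus has probability at most
\[
\Lambda q+\Lambda(2G)^n(2B+1)L^{-1.76n}+(2B+1)L^{-0.88n}\le L^{-0.7n}.
\]
It follows that $\P(\mathcal E_1\cap\mathcal E_2)-\P(\mathcal E_1)\P(\mathcal E_2)\ge L^{-n}$.

Since $\tau\ge2GL$, the two events depend on time intervals that are at least $(\tau-2G-1)\Delta\ge L$ apart. Apply the Markov property at the end of the first interval, and use the standard monotone coupling \cite[Chapter III]{Lig}. The covariance is at most the probability that the processes restarted from $\mathbf 1$ and $\mathbf 0$ disagree somewhere in the space-time box that determines $\mathcal E_2$. The flip rates are at most $1$, so a disagreement at a site lasts one unit of time with probability at least $e^{-2}$. A given site therefore disagrees at some time in $[s,s+1]$ with probability at most $e^2\delta(s)$. We conclude that
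\[
L^{-n}\le e^2(2G+1)^{d+1}\delta(L),
\]
so that $\delta(L_k)\ge L_k^{-2n}$ for all large $k$. By monotonicity, $\delta(t)\ge t^{-2mn}$ for large $t$. This proves (ii) and completes the proof of Theorem \ref{t:main}. Corollary \ref{c:main} follows by taking the open ball of radius $\varepsilon$ around $c$ in $\mathscr M_R$.\qed

\end{document}
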